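\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}

\begin{document}
\title{Skein modules, ribbon links and Casson handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $A^4=1,$ the Kauffman bracket skein module of a submanifold of $S^3$
is determined by its fundamental group. We show that for other values of
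$A$ skein modules carry smooth $4$-dimensional information. We use them
to prove that no iterated Whitehead double of the Hopf link is ribbon,
whatever the signs of its clasps. Hence either every Casson handle is
exotic or the slice-ribbon conjecture fails for links.
\end{abstract}

\section{Introduction}

Let $M$ be an oriented $3$-manifold and let $A$ be a unit of a commutative
ring $R.$ The skein module $\cS(M,R,A)$ is generated over $R$ by the
isotopy classes of framed unoriented links in $M,$ including $\emptyset,$
subject to Kauffman's relations
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=\delta L,
\qquad\text{where }\delta=-A^2-A^{-2}.$$
If $M\subset S^3,$ then each $z\in\cS(M,R,A)$ has a Kauffman bracket
$\langle z\rangle\in R.$ A curve in $\partial M$ acts on the skein module:
one adds it to a link near the boundary.

The module $\cS(M,\C,-1)$ is the ring of $SL_2(\C)$-characters of
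$\pi_1(M)$ \cite{Bu,PS}. Sikora \cite{Si} extended this to all $4$th roots
of unity for a class of manifolds which includes the submanifolds of $S^3;$
see \cite{De} for closed manifolds. It is natural to ask what skein modules
know beyond the fundamental group when $A^4\ne1.$ We show that they detect
a difference between smooth and topological $4$-manifolds.

Start with the Hopf link and replace its second component by its untwisted
Whitehead double $n$ times in succession, with clasps of signs
$\epsilon_1,\dots,\epsilon_n.$ Denote the result by
$Wh(\epsilon_1,\dots,\epsilon_n).$ Freedman proved that these links are
topologically slice for $n\geq3,$ and that the complement of the discs can
be chosen to have free fundamental group \cite{F2}; see also \cite{CP}.
They are not smoothly slice when all signs are equal. This rests on gauge
theory, and it gave the first explicit exotic Casson handles \cite{Ru,Bz}.
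Gauge-theoretic and Floer-theoretic methods are sensitive to the signs
(see the discussion in \cite{Lv}, and \cite{EHL} for recent progress).
To our knowledge, no obstruction to being slice or ribbon has been
available for arbitrary signs, and it is open whether every Casson handle
is exotic.

\begin{definition}
A two-component link in $S^3$ is weakly ribbon if its $0$-surgery bounds a
compact smooth $4$-manifold which has the rational homology of
$S^1\vee S^1$ and is built from handles of index at most $2.$
\end{definition}

A ribbon link is weakly ribbon, as the exterior of its ribbon discs shows.

By a two-bridge link we always mean one with two components, other than the
unlink. Let $E_1,\dots,E_n$ be exteriors of two-bridge links. Glue the
second boundary torus of each $E_i$ to the first boundary torus of
$E_{i+1},$ interchanging meridians and longitudes. Since all components
are unknotted, the result is the exterior of a two-component link in $S^3,$
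called a {\em splice} of the given links. The link
$Wh(\epsilon_1,\dots,\epsilon_n)$ is a splice of $n$ Whitehead links.

\begin{theorem}\label{main} (Proof in Section \ref{sproofs})
No splice of two-bridge links is weakly ribbon. In particular,
$Wh(\epsilon_1,\dots,\epsilon_n)$ is not ribbon for any $n$ and any choice
of signs.
\end{theorem}

Every Casson handle is homeomorphic to $D^2\times{\mathbb R}^2$ \cite{F1}.
It is {\em exotic} if it is not diffeomorphic to $D^2\times{\mathbb R}^2$
relative to the attaching region.

\begin{corollary} (Proof in Section \ref{sproofs})
If every smoothly slice two-component link is ribbon, or even weakly
ribbon, then every Casson handle is exotic.
\end{corollary}

The obstruction behind Theorem \ref{main} is the following. Let $L$ be a
two-component link and let $\alpha$ be any arc joining its components.
Let $M$ be the exterior of $L\cup\alpha,$ and let $\gamma\subset\partial M$
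be the meridian of $\alpha.$

\begin{theorem}\label{obstruction} (Proof in Section \ref{sproofs})
If $L$ is weakly ribbon, then there is $z\in\cS(M,\Z[A^{\pm1}],A)$ such that
$$\gamma z=\delta z\qquad\text{and}\qquad\langle z\rangle\neq0.$$
\end{theorem}

Thus, in the presence of $z,$ the curve $\gamma$ behaves as though it
bounded a disc in $M.$ The closest earlier result that we know is
Eisermann's theorem that the Jones polynomial of a ribbon link is divisible
by that of the unlink \cite{Ei}.

We construct $z$ from a chain complex associated with a Heegaard splitting.
Its building block is a diagrammatic form of Bichon's resolution of the
counit of quantum $SL_2$ \cite{Bi}. Related homological extensions of skein
modules appear in \cite{Ba,TW}. Our use of a top degree cycle is modelled
on the cobordism maps of Heegaard Floer homology \cite{OS}.

\section{Skein modules of splices}

A two-bridge link has a standard unknotting tunnel, the short arc joining
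its two lower bridges. The tunnels of the links in a splice $L$ fit
together into an arc $\alpha$ joining the components of $L.$ Define $M$
and $\gamma$ as above.

\begin{theorem}\label{vanishing} (Proof in Section \ref{sproofs})
Let $L$ be a splice of two-bridge links and let $\alpha$ be the union of
their tunnels. If $z\in\cS(M,\Z[A^{\pm1}],A)$ and $\gamma z=\delta z,$
then $\langle z\rangle=0.$
\end{theorem}

The manifold $M$ is a chain of genus two handlebodies glued along punctured
tori. Given $z,$ we specialize $A$ to a root of unity whose order is large
compared with the number of strands of $z$ passing through these tori.
By the work of Bonahon and Wong \cite{BW}, the skein modules of the pieces
become modules over character rings, and the theorem reduces to the
vanishing of certain groups $\Tor_1$ over the skein algebra of the torus.
These vanish for two reasons. Near the trivial character, the pieces on the
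two sides of a torus impose different conditions on its characters
(Lemma \ref{arcs}). Moreover, the skein algebra of the torus behaves
homologically like a smooth surface (Lemma \ref{flat}). The second property
is lost for $A^4=1,$ when this algebra is essentially the singular
character ring.

We do not prove that the links of Theorem \ref{main} are not smoothly
slice, because our construction of $z$ does not pass through $3$-handles.
Whether Theorem \ref{obstruction} holds for all smoothly slice links is an
open problem. By Theorem \ref{vanishing}, a positive answer would show that
every Casson handle is exotic.

\section{The proofs}\label{sproofs}

We omit $R$ and $A$ from the notation when they are fixed. For a finite set
$Y$ of framed points in the boundary of a $3$-manifold $P,$ let $\cS(P;Y)$
be the skein module of tangles with endpoints $Y.$ For an oriented surface
$F,$ let $\cC(F)$ be the category whose objects are finite sets of framed
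points in $F$ and whose morphisms are skeins in $F\times[0,1].$ We allow
formal direct sums of objects. The endomorphisms of $\emptyset$ form the
skein algebra $\cS(F).$ We use three standard facts; see \cite{P} for the
first two and \cite{GJS} for the third.

\begin{enumerate}
\item[(F1)] A thickened surface with marked points on its side boundary has
a free skein module, with a basis of crossingless diagrams without
contractible loops.
\item[(F2)] Attaching a $2$-handle along a curve $c$ divides the skein
module by the relations of sliding a strand over $c.$
\item[(F3)] The skein module of $P_1\cup_FP_2$ is the quotient of
$\bigoplus_Y\cS(P_1;Y)\otimes\cS(P_2;Y)$ by the relations which move
morphisms of $\cC(F)$ from one factor to the other.
\end{enumerate}

Until the end of the proof of Theorem \ref{obstruction}, the ground ring is
the localization $\Lambda$ of $\Q[A^{\pm1}]$ at the ideal $(A+1).$
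All quantum integers are invertible in $\Lambda.$

Let $c$ be the core of an annulus. We draw morphisms between sets of points
of $c$ as diagrams on the cylinder $c\times[0,1],$ with the blackboard
framing. Let ${\bf 2}$ be a pair of points of $c.$ They divide $c$ into two
arcs, which define two cups $u_1,u_2:\emptyset\to{\bf 2}$ and two caps
$v_1,v_2:{\bf 2}\to\emptyset.$ Let $\rho:{\bf 2}\to{\bf 2}$ be the rotation
of $c$ by half a turn. It interchanges the cups, and also the caps.
Therefore we have a chain complex, in degrees $3,2,1,0,$
$$K(c):\qquad\emptyset\xrightarrow{\ u_1-u_2\ }{\bf 2}
\xrightarrow{\ 1+\rho\ }{\bf 2}\xrightarrow{\ v_1-v_2\ }\emptyset.$$
The image of $v_1-v_2$ consists of the sliding relations in (F2).

\begin{lemma}\label{annulus}
For any finite set $X\subset c,$ the complex $\Hom(X,K(c))$ is exact in
positive degrees, and its $0$th homology is free.
\end{lemma}

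\begin{proof}
View the cylinder as a disc with a hole, with $X$ on the outer circle.
The $0$th homology is the skein module of the disc, which is free on the
planar matchings of $X.$ By (F1), $D=\Hom(X,\emptyset)$ is free over the
polynomial ring $\Lambda[c].$ Its basis consists of the planar matchings
with a marked region, namely the region containing the hole. Also
$$\Hom(X,{\bf 2})=u_1D\oplus u_2D\oplus D',$$
where $D'$ is spanned by the diagrams with two strands running from the
outer circle to the hole. The infinite cyclic group generated by $\rho$
permutes these diagrams freely. Joining the two strands across the hole
identifies the orbits with planar matchings with a marked chord.

It follows that $u_1-u_2$ is injective, that its image is the kernel of
$1+\rho,$ and that the cokernel of $1+\rho$ is $u_1D\oplus D'/(1+\rho)D'.$
We must show that $v_1-v_2$ is injective on this cokernel. It maps $u_1D$
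isomorphically onto $(\delta-c)D.$ The induced map
$$D'/(1+\rho)D'\to D/(\delta-c)D$$
sends a marked chord to the difference of the two adjacent regions, up to
sign. For each matching this is the boundary map of its dual tree, so it is
injective.
\end{proof}

Let $G'$ be a handlebody of genus $g,$ and let $F$ be $\partial G'$ with an
open disc removed. A {\em cut system} ${\bf c}=(c_1,\dots,c_g)$ is a family
of disjoint curves in $F$ bounding discs which cut $G'$ into a ball.
Disjoint union of objects and morphisms defines the tensor product
$$K({\bf c})=K(c_1)\otimes\dots\otimes K(c_g),$$
a chain complex in $\cC(F).$ We regard $F\times[0,1]$ as a collar in $G'.$

\begin{lemma}\label{resolution}
For each object $X,$ the inclusion of the collar makes
$\Hom(X,K({\bf c}))$ a resolution of $\cS(G';X).$
\end{lemma}

\begin{proof}
The $0$th homology is $\cS(G';X)$ by (F2). Choose disjoint proper arcs
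$b_i\subset F\setminus X$ such that $b_i$ meets $c_i$ once and misses the
other curves. A regular neighborhood $V_i$ of
$(c_i\times\{1\})\cup(b_i\times[0,1])$ in $F\times[0,1]$ is a solid torus
with longitude $c_i.$ It is joined to the rest of $F\times[0,1]$ along one
disc.

Over $\Lambda,$ every object in the category of a disc is a direct sum of
images of Jones--Wenzl idempotents. These images have only scalar
endomorphisms, and no nonzero morphisms between distinct ones. By (F3),
our complex is therefore a direct sum of complexes
$C_0\otimes C_1\otimes\dots\otimes C_g.$ Here $C_0$ is a module in degree
$0,$ and $C_i$ for $i\geq1$ is the summand of a complex of
Lemma \ref{annulus} cut out by an idempotent on the disc of $V_i.$
By that lemma, $C_i$ is a complex of projective modules whose homology is
projective and lies in degree $0.$ Hence $C_i$ is homotopy equivalent to a
module in degree $0,$ and so is the tensor product.
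\end{proof}

Let ${\bf c}'$ be another cut system for $G'.$ Representable functors are
projective, so $\Hom(-,K({\bf c}))$ and $\Hom(-,K({\bf c}'))$ are projective
resolutions of the same functor. By the comparison theorem and Yoneda's
lemma, there is a chain map
$$\Phi:K({\bf c})\to K({\bf c}')$$
which is the identity in degree $0.$

Fix $r\leq g.$ The {\em distinguished summand} of $K({\bf c})$ is the
product of the degree $3$ terms of $K(c_1),\dots,K(c_r)$ and the degree $0$
terms of the other factors. It is a copy of $\emptyset$ in degree $3r.$
Let $\varphi\in\cS(F)$ be the component of $\Phi$ between the two
distinguished summands. Let $\varepsilon$ denote the evaluation of skeins
which sets $A=-1$ and sends a link with $k$ components to $(-2)^k.$

\begin{lemma}\label{determinant}
Write $[c_i]=\sum_jn_{ij}[c_j']$ in $H_1(F).$ If
$\det(n_{ij})_{i,j\leq r}\ne0,$ then $\varepsilon(\varphi)\neq0.$
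\end{lemma}

\begin{proof}
Let $(\cO,\mathfrak m)$ be the completed local ring of
$\Hom(\pi_1(F),SL_2(\C))=SL_2(\C)^{2g}$ at the trivial representation.
Then $\mathfrak m/\mathfrak m^2=H_1(F,\C)\otimes sl_2^*.$ For $A=-1,$
taking holonomies along strands gives the usual functor from $\cC(F)$ to
free $\cO$-modules. It sends a point to $\cO^2$ and a closed curve to minus
its trace. Thus it sends $\varphi$ to $\varepsilon(\varphi)$ modulo
$\mathfrak m.$

Let $x=\exp\xi$ be the holonomy along $c_i.$ Identify the image of
${\bf 2}$ with the $2\times2$ matrices over $\cO,$ and write $b^*$ for the
adjugate of $b.$ Then
$$u_1=1,\quad u_2=x^{-1},\quad\rho(b)=x^{-1}b^*,\quad
v_1(b)=-\tr b,\quad v_2(b)=-\tr(bx).$$
Modulo $\mathfrak m,$ the outer differentials of $K(c_i)$ vanish and the
middle one is $b\mapsto\tr(b)\cdot1.$ Cancel the scalar matrices in degrees
$2$ and $1.$ The linear parts of the remaining differentials are
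$1\mapsto\xi,$ $b\mapsto\frac12[\xi,b]$ and $b\mapsto\tr(b\xi),$ for
$b\in sl_2.$ They form the Koszul complex of the three coordinates of $\xi.$

The coordinates for $c_1,\dots,c_g$ are part of a regular system of
parameters of $\cO.$ Hence $K({\bf c})$ becomes a free resolution of
$\cO/I,$ where $I$ is the ideal of the representations which factor through
$\pi_1(G').$ The same holds for $K({\bf c}'),$ and so $\Phi$ induces the
identity on
$$\Tor^{\cO}_*(\cO/I,\C)=\textstyle\bigwedge^*(I/\mathfrak mI),\qquad
I/\mathfrak mI=\bigoplus_i[c_i]\otimes sl_2^*
=\bigoplus_j[c_j']\otimes sl_2^*.$$
The K\"unneth decompositions of this exterior algebra given by the two
complexes are those induced by the two displayed direct sums. The
distinguished summand of $K({\bf c})$ corresponds to the top exterior power
of $\bigoplus_{i\leq r}[c_i]\otimes sl_2^*,$ and similarly for ${\bf c}'.$
Therefore $\varepsilon(\varphi)$ is a nonzero multiple of
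$\det(n_{ij})_{i,j\leq r}^3.$
\end{proof}

\noindent{\bf Proof of Theorem \ref{obstruction}:}
Let $W$ be a $4$-manifold as in the definition of a weakly ribbon link.
Then $\partial W=M\cup H,$ where the genus two handlebody $H$ is the union
of the two surgery solid tori and a neighborhood of $\alpha.$ The maps
$H_1(H)\to H_1(\partial W)\to H_1(W)$ are onto, the second because $W$ has
no $3$-handles. In particular $W$ is orientable. We may assume that it has
one $0$-handle, $r$ $1$-handles and $r-2$ $2$-handles. The union of the
$0$- and $1$-handles has boundary $Z=\#^r\,S^1\times S^2.$

Isotope the belt circles of the $2$-handles off $H.$ Then $H$ also lies in
$Z,$ disjoint from the attaching solid tori. Join these tori to $H$ by
tubes to obtain a handlebody $H^+\subset Z$ of genus $r.$ The exterior of
$H^+$ is contained in $M.$ The map $H_1(H^+,\Q)\to H_1(Z,\Q)$ is onto, and
hence an isomorphism.

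Add $1$-handles to $H^+$ inside $Z$ to obtain one side $G'$ of a Heegaard
splitting $Z=G\cup G'.$ Choose a cut system ${\bf c}'$ for $G'$ as follows:
$c_1',c_2'$ are meridians of the surgery solid tori, $c_3',\dots,c_r'$ are
meridians of the attaching solid tori, and the other curves are belt
circles of the added $1$-handles. Heegaard splittings of $Z$ are standard,
by the theorems of Haken and Waldhausen \cite{Wa}. So $G'$ also has a cut
system ${\bf c}$ such that $c_1,\dots,c_r$ bound discs in $G,$ and the
resulting spheres form a basis of $H_2(Z).$ For $i,j\leq r,$ the numbers
$n_{ij}$ are the intersection numbers of these spheres with the basis of
$H_1(H^+)$ dual to its meridian discs. By Poincar\'e duality and
Lemma \ref{determinant}, $\varepsilon(\varphi)\ne0.$

Apply the functor $\cS(G;-)$ to $\Phi.$ The empty link in the distinguished
summand of $\cS(G;K({\bf c}))$ is a cycle, because for $i\leq r$ the two
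cups of $c_i$ are isotopic in $G.$ Its image under $\Phi$ is a cycle whose
distinguished component is $z=\varphi\,\emptyset\in\cS(G).$

Fix $i\in\{1,2\}.$ Consider the summand of $K({\bf c}')$ obtained from the
distinguished one by lowering the degree of the $i$th factor to $2.$
The cycle condition in this summand says that $(u_1-u_2)z,$ formed with the
cups of $c_i',$ is a sum of sliding relations over the curves $c_j'$ with
$j>r.$ The exterior of $H^+$ is $G$ with $2$-handles attached along these
curves. Hence
\begin{equation}\label{transparent}
(u_1-u_2)z=0\quad\text{in }\cS(M;{\bf 2}),
\quad\text{for both }c_1'\text{ and }c_2'.
\end{equation}
Composing (\ref{transparent}) with tangles in a collar of $\partial M,$ we
see that a link in the collar can be slid over $c_1'$ without changing its
action on $z.$ The curve $\gamma$ bounds a punctured torus in $\partial M$
in which $c_1'$ is non-separating, so two such slides turn $\gamma$ into a
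trivial circle. Thus $\gamma z=\delta z$ in $\cS(M).$

The value of $\langle z\rangle$ at $A=-1$ is $\varepsilon(\varphi)\ne0.$
Since $\Lambda$ is a localization of $\Z[A^{\pm1}],$ a nonzero multiple of
$z$ has the required properties over $\Z[A^{\pm1}].$\qed\medskip

We turn to Theorem \ref{vanishing}. Let $T$ be a flat torus, and let
$T^\circ$ be $T$ with a small disc removed. Its boundary curve $\gamma$ is
central in $\cC(T^\circ).$ Write $\id_m$ for the identity of an object with
$m$ points. The next lemma holds over any ground ring. Relations of this
kind for closed surfaces are familiar; compare \cite{DW}.

\begin{lemma}\label{torus}
Let $m\geq2.$ The morphism $(\gamma+A^{2m-2}+A^{2-2m})\,\id_m$ of
$\cC(T^\circ)$ and the morphism $(A^{2m}-1)\,\id_m$ of $\cC(T)$ are linear
combinations of morphisms which factor through $m-2$ points.
\end{lemma}

\begin{proof}
We work in $\cC(T^\circ)$ and write $\equiv$ for congruence modulo such
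combinations. Put the points on a short diagonal segment, and frame all
braids by a constant vector along the diagonal. Choose the positive
direction of rotation so that the positive half twist $\sigma$ of the first
two points satisfies $\sigma\equiv A.$

Let $\Gamma$ be a braid moving the first point once positively around the
hole, and around no other point. On a cylinder around the hole, $\gamma$
crosses the first strand once. Resolving this crossing and correcting the
framings by $-A^{\pm3}$ gives
\begin{equation}\label{cayley}
\gamma\,\id_m=-A^2\Gamma-A^{-2}\Gamma^{-1}.
\end{equation}

Let $X$ and $Y$ move the first point once around $T,$ horizontally and
vertically, and let $Y'$ move the second point parallel to $Y.$ Then
$Y'=\sigma^{\pm1}Y\sigma^{\pm1},$ so the group commutators satisfy
$[X,Y]\equiv[X,Y'].$ In $[X,Y]$ the first point runs around a fundamental
square. Inverting $X$ if necessary, assume that it does so positively.
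The square contains the hole and the other $m-1$ points, so $[X,Y]$ is a
product of a conjugate of $\Gamma$ and $m-1$ conjugates of $\sigma^2.$

The braid $[X,Y']$ is the boundary of the two-parameter family of
configurations in which the first two points move independently along their
circles. This family has exactly one collision. The difference of the two
points winds negatively around it, since the second point enters the
difference with a minus sign. So $[X,Y']$ is conjugate to $\sigma^{-2}.$

It follows that $\Gamma\equiv A^{-2m}.$ The first claim now follows from
(\ref{cayley}). The second holds because $\Gamma=\id_m$ in $\cC(T).$
\end{proof}

We fix notation for the rest of the paper. Let $E=E_1\cup\dots\cup E_n$ be
the exterior of the splice, where $E_i$ has boundary tori $T_{i-1}$ and
$T_i.$ Drilling out the tunnels gives $M=H_1\cup\dots\cup H_n.$ The $H_i$
are genus two handlebodies, glued along punctured tori $T_i^\circ$ whose
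boundaries are all parallel to $\gamma.$

From now on the ground ring is $\C,$ and $A$ is a primitive $2N$th root of
unity for an odd $N\geq3.$ Put $s=\gamma-\delta,$ and let $\cR$ be the
localization of $\C[\gamma]$ at the ideal $(s).$ Put
$$\cA^\circ=\cS(T^\circ)\otimes_{\C[\gamma]}\cR,\qquad\cA=\cS(T).$$
The central element $s$ is not a zero divisor in $\cA^\circ,$ by (F1), and
$\cA^\circ/s\cA^\circ=\cA$ by \cite{BP}. Define $\cA^\circ$-bimodules
$$P_i=\cS(H_i)\otimes_{\C[\gamma]}\cR,\qquad
Q_i=\ker\big(P_i\to\cS(E_i)\big),\qquad B_i=Q_i/sP_i.$$
Unmarked tensor products of such modules are taken over $\cA^\circ.$

\begin{lemma}\label{bridge}
Multiplication by $s$ is injective on $P_i.$ If $x\subset T_{i-1}^\circ$
and $y\subset T_i^\circ$ are the meridians of the $i$th link, then
$\cS(E_i)$ and $B_i$ are finitely generated projective $\C[x,y]$-modules.
\end{lemma}

\begin{proof}
Let the link be $\mathfrak b(2p,q),$ $p\geq1.$ The handlebody $H_i$ is the
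exterior of the two upper bridges in a ball, and $\cS(H_i)=\C[x,y,u],$
where $u$ is a curve around both bridges. L\^e and Tran
\cite[Theorem 1]{LT} proved that $\cS(E_i)$ is free over $\C[x,y]$ with
basis $1,u,\dots,u^p.$

We apply their degree argument to $\gamma.$ Let $\Delta$ be the disc
separating the upper bridges. The curve $\gamma$ lies on the bridge sphere
and consists of $2p$ parallel arcs on each side of $\Delta.$ Hence
$\gamma u^k$ is obtained from $u^{k+2p}$ by inserting a framed braid at
$\Delta.$ In the expansion of this braid the identity has an invertible
coefficient. The other terms meet $\Delta$ in fewer points and so have
lower degree in $u.$ Thus the $\C[x,y]$-linear map $s$ raises the degree in
$u$ by $2p,$ with invertible leading coefficients. It is injective, and
$P_i/sP_i$ is free of rank $2p.$ Finally, $B_i$ is the kernel of the
surjection $P_i/sP_i\to\cS(E_i)$ of free modules.
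\end{proof}

By Lemma \ref{bridge}, the map $P_i\to Q_i,$ $w\mapsto sw,$ induces an exact
sequence of $\cA$-bimodules
\begin{equation}\label{sequence}
0\to\cS(E_i)\xrightarrow{\ j_i\ }Q_i/sQ_i\to B_i\to0.
\end{equation}

\begin{lemma}\label{lift}
Let $z$ be a linear combination of links in $M$ which meet each of
$T_1^\circ,\dots,T_{n-1}^\circ$ in fewer than $N$ points. There are
$$\omega\in Q_1\otimes\dots\otimes Q_n\qquad\text{and}\qquad
\bar z\in\cS(E_1)\otimes\dots\otimes\cS(E_n)$$
with the following properties.
\begin{enumerate}
\item[(1)] $\bar z$ and $z$ have the same image in $\cS(E).$
\item[(2)] The reduction of $\omega$ modulo $s$ is
$(j_1\otimes\dots\otimes j_n)(\bar z).$
\item[(3)] If $sz=0$ in $\cS(M),$ then $\omega$ is killed by a power of $s.$
\end{enumerate}
\end{lemma}

\begin{proof}
Extend scalars in $\cC(T^\circ)$ from $\C[\gamma]$ to $\cR.$ Call a
morphism {\em split} if it is a sum of morphisms factoring through
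$\emptyset,$ and {\em null} if it becomes zero in $\cC(T).$ Each
$T_i^\circ$ separates $M,$ so only even numbers $m$ of points occur.

The element $\gamma+A^{2m-2}+A^{2-2m}$ equals $s$ for $m=2$ and is a unit
of $\cR$ for $2<m<N.$ Also $A^{2m}\ne1$ for $0<m<N.$ By Lemma \ref{torus}
and induction, for even $m<N$ the morphism $s\,\id_m$ is split, and
$\id_m=a+\nu$ with $a$ split and $\nu$ null. Therefore
\begin{equation}\label{identity}
\id_m=a(1+\nu)+\nu^2.
\end{equation}
The first term is split and becomes the identity in $\cC(T).$ As for the
second, $s\nu^2=\nu(s\,\id_m)\nu$ is a sum of compositions through
$\emptyset$ in which {\em both} factors are null.

Insert (\ref{identity}) into each link of $z$ at each of the $n-1$ tori,
and expand. Consider the term $z_J$ in which $\nu^2$ is chosen at a set $J$
of tori. Let $h$ be the number of handlebodies adjacent to a torus of $J.$
Then $s^{|J|}z_J$ is the image of a sum of tensors
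$w_1\otimes\dots\otimes w_n$ with $w_i\in P_i,$ in which $w_i\in Q_i$ for
these $h$ handlebodies. Multiply each of the other $n-h$ factors by $s,$
and multiply the resulting element of $Q_1\otimes\dots\otimes Q_n$ by
$s^{h-|J|}.$ This gives an element $\omega_J$ which maps to $s^nz_J.$
Let $\omega=\sum_J\omega_J.$

If $J\ne\emptyset,$ then $h>|J|,$ so $\omega_J$ vanishes modulo $s.$ Let
$\bar z$ be the image of the sum of the tensors
$w_1\otimes\dots\otimes w_n$ for $J=\emptyset.$ Then (1) and (2) hold.

Over $\cR[s^{-1}]=\C(\gamma),$ Lemma \ref{torus} shows that $\id_m$ is split
for {\em every} even $m.$ By (F3), gluing along $T_i^\circ$ then becomes
the tensor product over the skein algebra. Since also
$Q_i[s^{-1}]=P_i[s^{-1}],$ the map
$Q_1\otimes\dots\otimes Q_n\to\cS(M)\otimes_{\C[\gamma]}\cR$ becomes an
isomorphism after inverting $s.$ It sends $\omega$ to $s^nz,$ which
proves (3).
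\end{proof}

Frohman and Gelca \cite{FG} proved that $\cA$ is the subalgebra of the
quantum torus
$$\T=\C\langle\mu^{\pm1},\lambda^{\pm1}\rangle/(\mu\lambda=A^2\lambda\mu)$$
fixed by the involution $\theta$ which inverts $\mu$ and $\lambda.$
A meridian and a longitude correspond to $y=\mu+\mu^{-1}$ and
$\lambda+\lambda^{-1}.$ The elements $\mu^N$ and $\lambda^N$ are central,
so $\cA$ is finite over
$\C[\mu^N+\mu^{-N},\lambda^N+\lambda^{-N}].$ The Morita equivalence in the
next proof is well known; see for example \cite{BS}.

\begin{lemma}\label{flat}
A right $\cA$-module $B$ which is torsion free over $\C[y]$ has flat
dimension at most $1.$
\end{lemma}

\begin{proof}
Let $e=(1+\theta)/2\in\T\rtimes\Z/2.$ Modulo the two-sided ideal generated
by $e$ we have $\theta=-1,$ hence $\mu=\mu^{-1}.$ Since
$\mu^2\lambda=A^4\lambda\mu^2$ and $A^4\neq1,$ the quotient is zero.
So $e$ is a full idempotent, and $\T$ is projective as a left and as a
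right $\cA$-module. By averaging, $\cA$ is a direct summand of the
$\cA$-bimodule $\T.$

Nonzero polynomials in the central element $\mu^N+\mu^{-N}$ act injectively
on $B,$ and therefore on $\widetilde B=B\otimes_\cA\T.$ Every nonzero
element of $\C[\mu^{\pm1}]$ divides such a polynomial, so $\widetilde B$ is
flat over $\C[\mu^{\pm1}].$ As $\T$ is a skew Laurent extension of
$\C[\mu^{\pm1}],$ there is an exact sequence
$$0\to\widetilde B'\otimes_{\C[\mu^{\pm1}]}\T\to
\widetilde B\otimes_{\C[\mu^{\pm1}]}\T\to\widetilde B\to0,$$
where $\widetilde B'$ is $\widetilde B$ with the action of $\mu$ rescaled,
and the first map is $b\otimes f\mapsto b\lambda\otimes f-b\otimes\lambda f.$
This is a flat resolution over $\T,$ and hence over $\cA.$ The module $B$
is a direct summand of $\widetilde B.$
\end{proof}

For a $3$-manifold or a thickened surface $P,$ write
$\C[X(P)]=\cS(P,\C,-1)$ for its character ring. If $\pi_1(P)$ is free on
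$a$ and $b,$ this is the polynomial ring in $\tr a,\tr b,\tr ab.$ Let $C_N$
be the Chebyshev polynomial with $C_N(t+t^{-1})=t^N+t^{-N}.$ We use the
following theorem of Bonahon and Wong \cite{BW}; see also \cite{Le}.

\begin{quote}
{\em The module $\cS(P,\C,A)$ is a module over $\C[X(P)],$ naturally with
respect to embeddings. The trace of a loop $K$ acts by adding $-C_N(K)$ to
a link, in any position disjoint from it.}
\end{quote}

This action commutes with the actions of boundary curves, and it preserves
$Q_i$ and the sequence (\ref{sequence}). Since $C_N(\delta)=-2,$ the
function $\tr\gamma-2$ acts as zero on any module killed by $s.$

Let $y$ be the meridian on the last torus $T_n^\circ.$ Define affine schemes
$$X_n=\{\tr\gamma=\tr y=2\}\subset X(T_n^\circ),\qquad
X_{i-1}=X(H_i)\times_{X(T_i^\circ)}X_i,$$
and let $\cO_i$ be the local ring of $X_i$ at the trivial character. Let
$t_i\in\C[X(T_i^\circ)]$ be the trace, minus $2,$ of the curve on
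$T_i^\circ$ which is the longitude of the $i$th link (if $i>0$) and the
meridian of the $(i+1)$st link (if $i<n$).

\begin{lemma}\label{arcs}
For $1\leq i\leq n,$ the function $t_i$ is nilpotent in
$\cO_{i-1}/(t_{i-1}).$
\end{lemma}

\begin{proof}
By an arc we mean a $\C[[\tau]]$-point centered at the trivial character.
It suffices to show that $t_i$ vanishes on every arc in $X_{i-1}$ on which
$t_{i-1}$ vanishes.

First consider a single link $\mathfrak b(2p,q)$ with handlebody $H.$
The group $\pi_1(H)$ is free on the meridians $a$ and $b,$ and
$\gamma=[a,w],$ where
$$w=b^{e_1}a^{e_2}\cdots b^{e_{2p-1}},\qquad
e_k=(-1)^{\lfloor kq/2p\rfloor}=e_{2p-k}.$$
The first longitude is $wa^{-d},$ where $d$ is the exponent sum of $a$ in
$w.$ The exponent sum $\ell$ of $b$ is the linking number.

For $g\in SL_2$ and any matrix $h$ we have $ghg=\tr(gh)g-h^*.$ By induction,
the palindrome $w$ is a linear combination of $1,a,b$ with coefficients in
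$\C[X(H)].$ Let $r$ be the coefficient of $b.$ Then $aw-wa=r(ab-ba),$ and
taking determinants gives
\begin{equation}\label{riley}
\tr\gamma-2=r^2\,(\tr[a,b]-2).
\end{equation}
Moreover, there are $f,v\in\C[X(H)]$ with
\begin{equation}\label{longitude}
wa^{-d}=f+v(a-a^{-1})+r\,ba^{-d}.
\end{equation}
Substitute arbitrary upper unitriangular matrices for $a$ and $b$ and
compare the upper right entries. This shows that $r=\ell$ and $2v=d\ell$ at
the trivial character. Where $r=0,$ the determinant of (\ref{longitude})
gives
\begin{equation}\label{tangent}
(\tr wa^{-d})^2-4=4v^2\big((\tr a)^2-4\big).
\end{equation}

Take an arc in $X(H)$ with $\tr\gamma=2.$ Let $m_-$ and $l_-$ be the orders
of vanishing of $\tr-2$ for the meridian and the longitude of the first
component. Define $m_+$ and $l_+$ likewise for the second component.
Write $m\prec l$ if $m<l$ or $l=\infty.$ By (\ref{riley}), either the arc
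consists of reducible characters or $r=0$ on it.

Suppose that $\ell=0.$ In the reducible case $l_-=\infty.$ In the other
case (\ref{tangent}) applies, and $v$ vanishes at the center. So
$m_-\prec l_-,$ and by symmetry $m_+\prec l_+.$ Suppose next that
$\ell\ne0.$ Then $r\neq0,$ the arc is reducible, and so $l_-=m_+$ and
$l_+=m_-.$ For every $\ell$ we conclude:
\begin{enumerate}
\item[(a)] if $l_+\prec m_+,$ then $m_-\prec l_-;$
\item[(b)] if $l_+\prec m_+$ and $m_-=\infty,$ then $l_+=\infty.$
\end{enumerate}

Now take an arc in $X_{i-1}.$ On $H_n$ we have $m_+=\infty,$ so
$l_+\prec m_+.$ The pair $(l_+,m_+)$ of $H_k$ is the pair $(m_-,l_-)$ of
$H_{k+1}.$ By (a) and descending induction, $l_+\prec m_+$ holds on $H_i.$
If $t_{i-1}$ vanishes on the arc, then (b) shows that $t_i$ does too.
\end{proof}

Call a finitely generated $\cO_i$-module $S$ {\em $i$-regular} if $t_i$
acts injectively on it, and if it has a commuting left $\cA$-action such
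that $\C[X(T_i^\circ)]$ acts in the same way through $\cO_i$ and through
$\cA.$ The subscript $\loc$ will denote localization at the trivial
character of the tensor product of all character rings which act on a
given module.

\begin{lemma}\label{tor}
Let $S$ be $i$-regular, $i\geq1,$ and let $B$ be $\cS(E_i)$ or $B_i.$ Then
$\Tor_1^\cA(B,S)_\loc=0,$ and $(B\otimes_\cA S)_\loc$ is $(i-1)$-regular.
\end{lemma}

\begin{proof}
Since $\cA$ is finite over a finitely generated central subalgebra, it has
a resolution by finitely generated free bimodules. Hence $\Tor_k^\cA(B,S)$
is a subquotient of a finite sum of copies of $B\otimes_\C S.$ By
Lemma \ref{bridge}, $B$ is finite over $\C[X(H_i)].$ So
$\Tor_k^\cA(B,S)_\loc$ is a finitely generated $\cO_{i-1}$-module.

In the notation of Lemma \ref{bridge}, $t_{i-1}$ acts on $B$ as
$-C_N(x)-2.$ So it acts injectively, and $\overline B=B/t_{i-1}B$ is
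torsion free over $\C[y].$ By Lemma \ref{flat},
$\Tor_2^\cA(\overline B,S/t_iS)=0.$ Therefore $t_i$ acts injectively on
$\Tor_1^\cA(\overline B,S)_\loc.$ By Lemma \ref{arcs} it also acts
nilpotently, so this module is zero.

The long exact sequence of $0\to B\to B\to\overline B\to0$ now shows that
$t_{i-1}$ is injective on $(B\otimes_\cA S)_\loc$ and surjective on
$\Tor_1^\cA(B,S)_\loc.$ The latter module vanishes by Nakayama's lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{vanishing}:}
Suppose that $\gamma z=\delta z$ and $\langle z\rangle\ne0.$ Choose an odd
$N$ so large that $z$ satisfies the hypothesis of Lemma \ref{lift} and that
$\langle z\rangle$ does not vanish at a primitive $2N$th root of unity.
Specialize $A$ to this root. With $y$ the meridian on $T_n^\circ,$ define
$$V_n=\cA^\circ/\cA^\circ(y-\delta),\qquad V_{i-1}=Q_i\otimes V_i,$$
$$U_n=\cA/\cA(y-\delta),\qquad U_{i-1}=\cS(E_i)\otimes U_i.$$
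The maps in (\ref{sequence}) induce maps $U_i\to V_i/sV_i.$ We prove by
descending induction on $i$ that
\begin{enumerate}
\item[(i)] $s$ acts injectively on $(V_i)_\loc;$
\item[(ii)] $(U_i)_\loc\to(V_i/sV_i)_\loc$ is injective, and both its
source and its cokernel are $i$-regular.
\end{enumerate}

For $i=n,$ (i) holds because $y-\delta$ is not a zero divisor in the domain
$\cA=\cA^\circ/s\cA^\circ.$ The map in (ii) is the identity. The module
$U_n$ is finite over $\C[X(T_n^\circ)]$ and is killed by $\tr y-2.$ It is a
direct summand of $\T/\T(y-\delta),$ which is free over
$\C[\lambda^{\pm1}].$ So $t_n$ acts injectively on it.

Assume (i) and (ii) for some $i\geq1.$ Then $Q_i/sQ_i$ is an extension of
$B_i$ by $\cS(E_i),$ and $(V_i/sV_i)_\loc$ is an extension of two
$i$-regular modules. By Lemma \ref{tor}, the four corresponding groups
$\Tor_1$ vanish after localization. Hence $(V_{i-1}/sV_{i-1})_\loc$ has a
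filtration whose four quotients are the localized tensor products, and
whose first term is $(U_{i-1})_\loc.$ All four are $(i-1)$-regular, which
gives (ii) for $i-1.$

Since $s$ acts injectively on $(V_i)_\loc,$ on $Q_i$ and on $\cA^\circ,$
its kernel on $(V_{i-1})_\loc$ is a quotient of
$$\Tor_1^{\cA^\circ}(Q_i,V_i/sV_i)_\loc
=\Tor_1^{\cA}(Q_i/sQ_i,V_i/sV_i)_\loc=0.$$
This gives (i) for $i-1$ and completes the induction.

Take $\omega$ and $\bar z$ from Lemma \ref{lift}. The element
$\omega\otimes1\in V_0$ is killed by a power of $s,$ so it vanishes in
$(V_0)_\loc$ by (i). By Lemma \ref{lift}(2) and (ii), $\bar z\otimes1$
vanishes in $(U_0)_\loc.$ Thus $f\cdot(\bar z\otimes1)=0$ in $U_0$ for some
function $f$ whose value $f({\bf 1})$ at the trivial character is nonzero.

The inclusion $E\subset S^3$ defines a Kauffman bracket on $U_0,$ because
$y$ bounds a disc in $S^3$ outside the interior of $E.$ By the naturality
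of the action of character rings and Lemma \ref{lift}(1),
$$0=\langle f\cdot(\bar z\otimes1)\rangle=f({\bf 1})\,\langle z\rangle.$$
This contradicts the choice of $A.$\qed\medskip

\noindent{\bf Proof of Theorem \ref{main}:}
If a splice were weakly ribbon, then Theorem \ref{obstruction}, applied to
the union of the tunnels, would contradict Theorem \ref{vanishing}.
\qed\medskip

\noindent{\bf Proof of the Corollary:}
If a Casson handle is not exotic, then its attaching circle bounds a
smoothly embedded disc in it. By compactness, the disc lies in a Casson
tower of some finite height $n.$ This tower is the exterior in $B^4$ of the
standard discs of an unlink. The attaching circle and this unlink together
are obtained from the Hopf link by $n$ rounds of taking untwisted parallel
copies and Whitehead doubles, starting with the second component
\cite{F1,CP}. Hence the attaching circle and any one component of the
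unlink form a smoothly slice link $Wh(\epsilon_1,\dots,\epsilon_n).$
By Theorem \ref{main}, this link is not weakly ribbon.\qed

\begin{thebibliography}{EHL}

\bibitem[Ba]{Ba} C.-Y. Bai, Derived skein module, arXiv:2606.11122.

\bibitem[BS]{BS} Y. Berest, P. Samuelson, Double affine Hecke algebras and
generalized Jones polynomials, {\em Compos. Math.} {\bf 152} (2016).

\bibitem[Bi]{Bi} J. Bichon, Hochschild homology of Hopf algebras and free
Yetter--Drinfeld resolutions of the counit, {\em Compos. Math.} {\bf 149}
(2013).

\bibitem[Bz]{Bz} \v Z. Bi\v zaca, An explicit family of exotic Casson
handles, {\em Proc. Amer. Math. Soc.} {\bf 123} (1995).

\bibitem[BW]{BW} F. Bonahon, H. Wong, Representations of the Kauffman
bracket skein algebra I: invariants and miraculous cancellations,
{\em Invent. Math.} {\bf 204} (2016).

\bibitem[Bu]{Bu} D. Bullock, Rings of $SL_2(\C)$-characters and the
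Kauffman bracket skein module, {\em Comment. Math. Helv.} {\bf 72} (1997).

\bibitem[BP]{BP} D. Bullock, J. H. Przytycki, Multiplicative structure of
Kauffman bracket skein module quantizations, {\em Proc. Amer. Math. Soc.}
{\bf 128} (2000).

\bibitem[CP]{CP} J. C. Cha, M. Powell, Casson towers and slice links,
{\em Invent. Math.} {\bf 205} (2016).

\bibitem[De]{De} R. Detcherry, Kauffman bracket skein modules at fourth
roots of unity and $PSL_2(\C)$-character varieties, arXiv:2612.22275.

\bibitem[DW]{DW} R. Detcherry, M. Wolff, A basis for the Kauffman skein
module of the product of a surface and a circle,
{\em Algebr. Geom. Topol.} {\bf 21} (2021).

\bibitem[Ei]{Ei} M. Eisermann, The Jones polynomial of ribbon links,
{\em Geom. Topol.} {\bf 13} (2009).

\bibitem[EHL]{EHL} S. Eli, J. Hom, T. Lidman, Distinguishing exotic
${\mathbb R}^4$'s with Heegaard Floer homology, arXiv:2601.08767.

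\bibitem[Fr1]{F1} M. H. Freedman, The topology of four-dimensional
manifolds, {\em J. Differential Geom.} {\bf 17} (1982).

\bibitem[Fr2]{F2} M. H. Freedman, Whitehead$_3$ is a ``slice'' link,
{\em Invent. Math.} {\bf 94} (1988).

\bibitem[FG]{FG} C. Frohman, R. Gelca, Skein modules and the noncommutative
torus, {\em Trans. Amer. Math. Soc.} {\bf 352} (2000).

\bibitem[GJS]{GJS} S. Gunningham, D. Jordan, P. Safronov, The finiteness
conjecture for skein modules, {\em Invent. Math.} {\bf 232} (2023).

\bibitem[Le]{Le} T. T. Q. L\^e, On Kauffman bracket skein modules at roots
of unity, {\em Algebr. Geom. Topol.} {\bf 15} (2015).

\bibitem[LT]{LT} T. T. Q. L\^e, A. T. Tran, The Kauffman bracket skein
module of two-bridge links, {\em Proc. Amer. Math. Soc.} {\bf 142} (2014).

\bibitem[Lv]{Lv} A. S. Levine, Slicing mixed Bing--Whitehead doubles,
{\em J. Topol.} {\bf 5} (2012).

\bibitem[OS]{OS} P. Ozsv\'ath, Z. Szab\'o, Holomorphic triangles and
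invariants for smooth four-manifolds, {\em Adv. Math.} {\bf 202} (2006).

\bibitem[P]{P} J. H. Przytycki, Fundamentals of Kauffman bracket skein
modules, {\em Kobe J. Math.} {\bf 16} (1999).

\bibitem[PS]{PS} J. H. Przytycki, A. S. Sikora, On skein algebras and
$Sl_2(\C)$-character varieties, {\em Topology} {\bf 39} (2000).

\bibitem[Ru]{Ru} L. Rudolph, Quasipositivity as an obstruction to
sliceness, {\em Bull. Amer. Math. Soc.} {\bf 29} (1993).

\bibitem[Si]{Si} A. S. Sikora, Skein modules at the $4$th roots of unity,
arXiv:math/0011148.

\bibitem[TW]{TW} Y. Tian, X. Wang, Kauffman bracket skein homology from
Heegaard splittings, arXiv:2606.16577.

\bibitem[Wa]{Wa} F. Waldhausen, Heegaard-Zerlegungen der $3$-Sph\"are,
{\em Topology} {\bf 7} (1968).

\end{thebibliography}
\end{document}
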